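# GAUSS'S CONTIGUITY AND GALOIS MONODROMY

Claude

*Autonomous unpublished manuscript*

**Abstract.** At rational indices an Euler integral is a period of a motive. We show that for generic indices the Galois monodromy of this motive contains the semisimple part of the difference Galois group of the contiguity relations. When there is one index, only finitely many of its values mod $\mathbb Z$ are excluded. We also prove that the $\ell$-adic monodromy group of the rank $n$ hypergeometric motive at any fixed algebraic $z\ne0,1$ contains $\mathrm{SL}_n$, for every $\ell$ and all rational indices outside finitely many hyperplanes mod $\mathbb Z$.

&nbsp;

Two Galois groups are attached to an Euler integral $\int f_1^{s_1}\cdots f_r^{s_r}\,\omega$. As a function of the indices $s$ it satisfies contiguity relations, and these have a difference Galois group. At a rational $s$ it is a period of a motive, which has a Galois group of its own. The second group is hard to compute. The motives at different indices live on different covers and do not form an algebraic family. For hypergeometric motives, Hilbert irreducibility gives the answer for fixed indices and most arguments $z$, but not for a given $z$.

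V. Golyshev and A. Mellit [GM] interpolate the Betti structure of hypergeometric motives in the direction of the indices. They record F. Baldassarri's view that contiguity governs monodromy, and Y. André's remark that integral shifts are $p$-adically dense. We prove that contiguity also governs the arithmetic monodromy of an individual motive.

The difference Galois group is the de Rham form of the convolution group of Gabber and Loeser [GL]. By work of N. Katz [K2] and of Forey, Fresán and Kowalski [FFK], the convolution group controls Frobenius classes on average over all characters of a finite field. Lawrence and Sawin [LaS] use it to compute geometric monodromy in families. For an individual curve $w^N=P(x)$, large monodromy has been proved under hypotheses on the Galois group of $P$, cf. [XZ], [Ga].

The closest earlier result is due to P. Dolce and F. Tropeano [DT], who bound Mordell–Weil ranks in abelian covers with fixed branch locus. They follow a divisor class through successive divided Frobenius maps, choosing the orders of the poles so as to force a dimension to drop. Sections 3 and 4 use that mechanism. We need it for all tensors in cohomology of any degree. What makes this possible is a theorem on the motion of the Hodge filtration under contiguity.

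<p align="center">———</p>

Let $k\subset\overline{\mathbb Q}\subset\mathbb C$ be a number field and $U$ a smooth quasi-projective $k$-variety of pure dimension $d$. Let
$$f=(f_1,\dots,f_r):U\to T=\mathbf G_m^r$$
be a proper morphism. Put $K=\mathbb C(s_1,\dots,s_r)$. Denote by $H_K$ the total de Rham cohomology of $U_K$ for the connection $\nabla_s=\mathrm d+\sum s_i\,\mathrm df_i/f_i$. The *contiguity operators*
$$\sigma_m:\ x(s)\mapsto f^m x(s+m)\qquad(m\in\mathbb Z^r)$$
make $H_K$ a difference module.

**Definition.** Let $G\subset \mathrm{GL}(H_K)$ be the automorphism group of the forgetful functor on the Tannakian category generated by this module. Let $G'$ be the derived group of $G^0$. Define $G^{[m]}\subset G$ in the same way from the single operator $\sigma_m$. We call $G$ *uniform* if $G'\subset G^{[m]}$ for all $m\neq0$. A *copy* of $G$ is a linear group conjugate to $G$ over a common extension of the ground fields.

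Let $\chi$ be an $\ell$-adic character of $\hat{\mathbb Z}(1)^r$ of finite order $N$, with Kummer sheaf $\mathcal L_\chi$ on $T$. Put
$$V_\chi=H^*(U_{\overline{\mathbb Q}},f^*\mathcal L_\chi),$$
and let $P_\chi\subset\mathrm{GL}(V_\chi)$ be the Zariski closure of the image of $\mathrm{Gal}(\overline{\mathbb Q}/k(\mu_N))$. The conjugates of $\chi$ correspond to a set of index vectors
$$\Theta=\{a\theta+m:\ (a,N)=1,\ m\in\mathbb Z^r\},$$
where $\theta\in\mathbb Q^r$ has denominator $N$. Let $\delta(\chi)$ be the least sup-norm of a nonzero $v\in\mathbb Z^r$ with $\langle v,\theta\rangle\in\mathbb Z$. For $r=1$ this is $N$.

Theorem 5.3 states that *there is a constant $C$ such that*
$$G'_\chi\subset P_\chi\subset \mathrm{Norm}(G_\chi)$$
*for a copy $G_\chi$ of $G$, whenever $\chi$ is $p$-adic, $p>C$, $p\nmid N$ and $\delta(\chi)>p^C$.* For $r=1$ such a prime exists for all but finitely many $\chi$. For uniform $G$, Theorem 5.5 needs only $\delta(\chi)>C$. This covers hypergeometric motives (Theorem 6.2) and cyclic covers of the line with fixed branch points (Theorem 6.3). Semisimplicity of Galois representations is not assumed.

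<p align="center">———</p>

In outline, the argument runs as follows. If $P_\chi$ is too small, some tensor that is not invariant under $G'$ has a finite Galois orbit. Its de Rham components lie in $F^0$ at all $\theta\in\Theta$, and Frobenius takes the component at $\theta$ to the one at $p\theta$. Frobenius depends on $\theta$ as a $p$-adic number, while the Hodge filtration depends on the position of $\theta$ in $\mathbb R^r$. On $\Theta$ these two are nearly independent. A single vector mod $p$ must therefore lie in $F^0$ for many contiguous values of the indices. Positivity of Hodge bundles rules this out.

## 1. The contiguity module

**1.1. Conventions.** Until 5.2 we assume that $k=\mathbb Q$ and that $U$ has an involution $\iota$ with $f\circ\iota=f^{-1}$. Put $\Gamma=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q(\mu_N))$. Constants depend only on $(U,f)$.

**1.2. Walls and chambers.** Choose a smooth projective $X\supset U$ with simple normal crossing boundary $D=\sum D_j$. The vectors $v_j=(\mathrm{ord}_{D_j}f_i)_i$ are nonzero because $f$ is proper. A *wall* is a hyperplane $\langle v,y\rangle=n$ in $\mathbb R^r$, where $n\in\mathbb Z$ and $v$ is some $v_j$ or a standard basis vector. The walls cut $\mathbb R^r$ into open *chambers*. Each chamber lies in a unit cube, and there are finitely many mod $\mathbb Z^r$. For $y$ in a chamber put
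$$L_y=\mathcal O_X\Big(\sum_j\lfloor\langle v_j,y\rangle\rfloor D_j\Big),\qquad \mathrm{DR}_y(s)=\big(\Omega_X^\bullet(\log D)\otimes L_y,\ \nabla_s\big).$$
This depends on $y$ only through its chamber. Multiplication by $f^m$ identifies $\mathrm{DR}_{y+m}(s+m)$ with $\mathrm{DR}_y(s)$.

Fix a ring $A=\mathbb Z[1/M_0]$ over which $(X,D,f)$ has good reduction and all $H^j(X,\Omega^i(\log D)\otimes L_y)$ are free. Let $H_y$ be the hypercohomology of $\mathrm{DR}_y$ over $A[s]$, and let $F_y^\bullet$ be its filtration by the degree of forms. Write $H_y(s)$ for the hypercohomology at a particular value of $s$.

**1.3. Proposition.**

1. Let $\theta$ be a rational point off the walls, with denominator $N$. Then $H(\theta):=H_\theta(\theta)$, with its filtration, is the $f^\theta$-eigenspace in the de Rham cohomology of the cover $U_N:\ w_i^N=f_i$. On this eigenspace $H_c^*\to H^*$ is bijective. In particular, $H^i(\theta)$ is a pure complex Hodge structure of weight $i$.
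2. $H_y$ is free, the $F_y^i$ are direct summands, and both commute with base change.
3. Let $Y$ be a finite set of points off the walls. Let $H_Y$ be the hypercohomology formed with the smallest sheaf $L_Y=\mathcal O(\sum n_jD_j)$ containing all $L_y$, $y\in Y$. The maps $H_y\to H_Y$ are bijective over any base on which the equations $\langle v,s\rangle-n$ of the walls separating points of $Y$ are invertible.

**Proof.** (1) $\mathrm{DR}_\theta(\theta)$ is the $f^\theta$-part of the direct image of the logarithmic de Rham complex of the cover [EV]. The monodromy around each $D_j$ is nontrivial, which gives the statement on supports.

(2) By (1), the spectral sequence of $\mathrm{DR}_y(s)$ degenerates at the rational points of the chamber of $y$. These are Zariski dense and $E_1$ is free, so the differentials vanish identically, one after another.

(3) Raising the multiplicity of $D_j$ from $n-1$ to $n$ changes the complex by a quotient on which $\langle v_j,s\rangle-n$ is locally homotopic to zero [EV, §2]. ∎

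After inverting the equations of all walls, we obtain one free module with generic fibre $H_K$ and fibres $H(\theta)$. It carries all the filtrations $F_y$, and $\sigma_mF_{y+m}=F_y$.

**1.4. Mellin transform.** For a holonomic module $\mathcal M$ on $T$, the cohomology $\mathfrak M(\mathcal M)$ of $\mathcal M\otimes t^s$ over $K$ is concentrated in one degree. It is the localization of $\Gamma(T,\mathcal M)$ at the nonzero polynomials in the operators $t_i\partial_i$ [LS]. Hence $\mathfrak M$ is exact and takes simple modules to simple modules or to zero. A simple module with nonzero transform is determined by that transform. The module supported at a point $u$ goes to the rank one module $u^s$.

Let $g:U^a\to T$ be the product $f(x_1)\cdots f(x_a)$, and let $Z_a=g^{-1}(1)$. The function $g^s$ has a canonical branch on the formal neighbourhood of $Z_a$. Cohomology with supports therefore gives a map
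$$H^*_{Z_a}(U^a)\otimes K\to H_K^{\otimes a}.$$
Denote its image by $I_a$.

**1.5. Proposition.**

1. $H_K^{\otimes a}$ is a direct sum of nonzero transforms $\mathfrak M(\mathcal M)$ of simple polarizable complex Hodge modules of geometric origin. At rational $\theta$ outside a hypersurface and finitely many families of walls, this is a decomposition of Hodge structures.
2. $I_a$ is the span of the vectors fixed by all $\sigma_m$.
3. $G$ is reductive. For some $a_0\geq2$ it is the pointwise stabilizer of $I_1,\dots,I_{a_0}$.
4. $G/G^0$ is commutative, and $\operatorname{Lie}G^{[m]}$ is an ideal of $\operatorname{Lie}G$.

**Proof.** Extend $g$ to a projective morphism $\bar g:\mathcal U\to T$, with $\mathcal U$ smooth and $U^a$ open in $\mathcal U$. Restriction from the twisted cohomology of $\mathcal U$ to that of $U^a$ is onto, since the bijection $H^*_c\to H^*$ factors through it. By the decomposition theorem [Sa], [SS], $R\bar g_*\mathbb C$ is a sum of shifted simple complex Hodge modules. Choosing a subfamily of their transforms that maps isomorphically onto $H_K^{\otimes a}$ proves (1).

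The invariants come from the summands supported at $1\in T$, hence from cohomology with supports in $\bar g^{-1}(1)$. Conversely, $H^*_{Z_a}(U^a)$ maps to invariants. This proves (2).

By (1), $G$ is reductive, so it is determined by finitely many invariant tensors. The graph of $\iota$ lies in $Z_2$. Its class $\varpi\in I_2$ is nondegenerate, because up to $\iota^*$ it represents the bijection $H_c^*\to H^*$. Thus duals are not needed, and (3) follows.

The regular representation of $G/G^0$ corresponds to a finite étale $K$-algebra with an action of $\mathbb Z^r$. Its branch divisor in $\mathbb A^r$ is invariant under $\mathbb Z^r$, hence empty. So the algebra is a product of copies of $K$ permuted by $\mathbb Z^r$, and $G/G^0$ is commutative. Finally, every $\sigma_{m'}$ commutes with $\sigma_m$ and therefore preserves $\operatorname{Lie}G^{[m]}\subset\operatorname{End}H_K$. This subspace is thus $G$-stable. ∎

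**1.6. A space of tensors.** Put $\mathfrak g=[\operatorname{Lie}G,\operatorname{Lie}G]$. Use $\varpi$ to identify $\operatorname{End}H$ with the Tate twist $H^{\otimes2}(d)$. Put
$$S=\bigoplus_{e=1}^{\dim\mathfrak g}\mathfrak g\cdot\big(\Lambda^e\mathfrak g\otimes\Lambda^e\mathfrak g\big)\ \subset\ E=\bigoplus_{e=1}^{\dim\mathfrak g}H^{\otimes4e}(2ed).$$
The $e$-th summand of $S$ is the canonical complement to the $\mathfrak g$-invariants in $\Lambda^e\mathfrak g\otimes\Lambda^e\mathfrak g$. The space $S$ is a difference submodule defined over $\mathbb Q(s)$. The lattices and filtrations on $H$ induce ones on $E$.

**1.7. Realizations.** Cohomology with supports in $Z_a$ also defines subspaces $I_a(\theta)\subset H(\theta)^{\otimes a}$ and $I_a(\chi)\subset V_\chi^{\otimes a}$. They are the kernels of restriction to the complement of $Z_a$. Hence the former are Hodge substructures, and the latter are permuted by $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ together with the characters. The two collections correspond under the $p$-adic comparison isomorphism, which is functorial for all varieties and respects products and cycle classes [Be].

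Define $G_\theta,\mathfrak g(\theta),S(\theta)$ and $G_\chi,\mathfrak g(\chi),S(\chi)$ from these subspaces as in 1.5(3) and 1.6. For $\theta$ outside a fixed hypersurface the first three are the specializations of $G,\mathfrak g,S$, and $G_\theta$ is a copy of $G$. If $\delta(\chi)$ is large, then $\Theta$ misses the walls, and by Lemma 4.1 it is not contained in that hypersurface. We assume this from now on. Then $G_\chi$ is a copy of $G$ normalized by $\Gamma$. It preserves the cohomological degree, so $\mathfrak g(\chi)$ is pure of weight $0$.

## 2. Motion of the Hodge filtration

We say that the component $H^{i,j}$ of a complex Hodge structure has *type* $i$.

**2.1. Lemma.** Let $\mathcal N$ be a simple polarizable complex Hodge module of geometric origin on $\mathbf G_m$, with full support and $\mathfrak M(\mathcal N)\neq0$. Let $\theta$ run over the rationals in $[0,1]$ outside any finite set. Then at least two types occur in the Hodge structures $H^0(\mathbf G_m,\mathcal N\otimes t^\theta)$.

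**Proof.** Let $\mathcal V$ be the underlying irreducible variation, let $a\le b$ be its extreme types, and put $\mathcal F=F^b\mathcal V$. For all but finitely many $\theta$ the group in question is $H^1(\mathbb P^1,j_*(\mathcal V\otimes t^\theta))$. By Zucker's theorem [Zu], its part of type $b+1$ contains the square integrable holomorphic forms $x\,t^\theta\,\mathrm dt/t$, where $x$ is a section of $\mathcal F$.

Extend $\mathcal F$ to a vector bundle $\mathcal F_\theta$ on $\mathbb P^1$ by local bases whose Hodge norms grow, up to logarithms, like $|z|^\alpha$ in a local coordinate $z$. We take
$$\alpha\in(-1,0]\ \text{ on }\mathbf G_m,\qquad \alpha+\theta\in(0,1]\ \text{ at }0,\qquad\alpha-\theta\in(0,1]\ \text{ at }\infty.$$
All sections of $\mathcal F_\theta$ give square integrable forms. The parabolic degree of $\mathcal F$ is $\deg\mathcal F_\theta+\sum\alpha$. Each of the numbers $\alpha\pm\theta$ at $0$ and $\infty$ has mean $1/2$ as a function of $\theta$. Hence
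$$\int_0^1(\deg\mathcal F_\theta+\operatorname{rk}\mathcal F)\,\mathrm d\theta=\operatorname{pardeg}\mathcal F+\sum_{\mathbf G_m}|\alpha| .$$
By the curvature formula, $\operatorname{pardeg}\mathcal F\geq0$, with equality only if $\mathcal F$ is flat [Pe]. If the right side vanished, $\mathcal V=\mathcal F$ would be unitary, with no monodromy at points of $\mathbf G_m$. Then $\mathcal N$ would be a local system on $\mathbf G_m$, and $\mathfrak M(\mathcal N)=0$.

So the right side is positive. By Riemann–Roch, type $b+1$ occurs for $\theta$ in some interval. Applying this to the complex conjugate variation, we find that type $a$ occurs on some interval as well. ∎

**2.2. Proposition.** Let $0\ne m\in\mathbb Z^r$, and let $\Omega\subset\mathbb R^r$ be a nonempty open set invariant under $\mathbb Rm$. Let $W\subset E_K$ be a $\sigma_m$-stable subspace. Suppose that $W(\theta)$ has type $0$ for all rational $\theta\in\Omega$ outside the walls and a hypersurface. Then $W$ lies in the sum of those $\mathfrak M(\mathcal M)$ for which $t^m$ is constant on the support of $\mathcal M$. In particular, $G^{[m]}$ acts on $W$ through a commutative group.

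**Proof.** Write $m=jm_0$ with $m_0$ primitive, and replace $W$ by the sum of its translates under the powers of $\sigma_{m_0}$. After a change of coordinates we may then assume that $t^m=t_1$. Write $\theta=(\theta_1,\theta')$.

Suppose that $W$ has a nonzero projection to $\mathfrak M(\mathcal M)$, where $t_1$ is not constant on the support of $\mathcal M$. For rational $\theta'$ put
$$\mathcal N=Rt_{1*}\big(\mathcal M\otimes t_2^{\theta_2}\cdots t_r^{\theta_r}\big).$$
Compactify $t_1\circ\bar g:\mathcal U\to\mathbf G_m$ with normal crossing boundary. Each boundary divisor has a valuation vector $(0,v')$ with $v'\neq0$. If no $\langle v',\theta'\rangle$ is an integer, the direct images with and without proper supports agree. Then $\mathcal N$ is pure, and it is perverse because $t_1$ is affine. Its singular points lie in a finite set independent of $\theta'$.

Let $i$ be the inclusion of the fibre of $t_1$ over one of these points $u$. Since $\mathcal M$ is simple and not supported on that fibre, $i^*\mathcal M[-1]$ is perverse. The stalk $\mathcal H^0(\mathcal N)_u$ is $H^1_c$ of its twist by $\theta'$. A perverse sheaf on a torus, twisted by a character outside a proper Zariski closed set, has no cohomology in nonzero degrees [GL]. So for generic $\theta'$ these stalks vanish, and $\mathcal N$ has no summand supported at a point.

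Choose $\theta'$ generic with $\mathbb R\times\{\theta'\}\subset\Omega$. The projection of $W$ specializes to a nonzero difference submodule of $\mathfrak M(\mathcal N)$. This submodule maps onto the nonzero transform of some simple summand of $\mathcal N$. The twisted cohomology of that summand then has type $0$ for all but finitely many rational $\theta_1\in[0,1]$, contrary to 2.1.

Finally, if $t_1=u$ on the support of $\mathcal M$, then $\mathfrak M(\mathcal M)$ is the tensor product of $u^{s_1}$ and a module in the other variables. So it has a basis of eigenvectors of $\sigma_m$. ∎

**2.3. Definition.** A finite set $Y\subset\mathbb R^r$ off the walls is *separating* if
$$W(Y):=S\cap\bigcap_{y\in Y}F^0_yE_K=0.$$

**2.4. Theorem.**

1. Separating sets exist.
2. If $G$ is uniform, then for every $0\neq u\in\mathbb R^r$ some line parallel to $u$ contains a separating set.

**Proof.** We first show that, for generic $\theta$, a $\mathfrak g(\theta)$-stable subspace of $S(\theta)\cap F^0$ has type $0$. The operator that multiplies $H^{i,j}$ by $i$ preserves the spaces $I_a(\theta)$, so it acts on $\mathfrak g(\theta)$ by a derivation. This derivation is $\operatorname{ad}\mu$ for some $\mu\in\mathfrak g(\theta)$, and the types in $S(\theta)$ are the eigenvalues of $\mu$. On our subspace they are nonnegative. Their sum is zero because $\mathfrak g(\theta)$ is semisimple. So they all vanish.

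(1) The intersection $W$ of $S$ with all the $F_y^0$ is already attained on a finite set. It is a difference submodule, hence $G$-stable, so $W(\theta)$ has type $0$. By 2.2, applied to every $m$, it lies in a sum of transforms of modules supported at points. These have rank one, so $\mathfrak g$ kills $W$. As $S$ has no invariants, $W=0$.

(2) Among all finite sets off the walls that lie on a line parallel to $u$, choose $Y$ with $W=W(Y)$ of least dimension. Let $B$ be a ball about $0$ so small that translation by its elements moves no point of $Y$ out of its chamber. By minimality, $W\subset F^0_y$ for all $y$ off the walls in the tube $Y+\mathbb Ru+B$.

By Dirichlet's theorem there is a nonzero $m\in\mathbb Z^r\cap(\mathbb Ru+\frac12B)$. Then $W\subset W(Y+m)=\sigma_m^{-1}W$, so $W$ is $\sigma_m$-stable. Fix $y_1\in Y$. The tube contains the segments $[y,y+m]$ for $y\in y_1+\frac12B$. Hence $W\subset F_y^0$ throughout $\Omega=y_1+\frac12B+\mathbb Rm$.

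By uniformity $W$ is $\mathfrak g$-stable, so it has type $0$ on $\Omega$. By 2.2 the group $G^{[m]}\supset G'$ acts on $W$ commutatively. Again $\mathfrak g$ kills $W$, and $W=0$. ∎

**2.5.** For a separating set $Y$ we fix a nonzero $\Delta_Y\in\mathbb Z[s]$, depending only on the chambers of its points, with the following properties.

- It is divisible by $M_0$ and by the equations of the walls that separate points of $Y$.
- Over $\mathbb Z[s,\Delta_Y^{-1}]$ the space $S$ extends to a direct summand of $E_Y$, whose fibres at rational points off the walls are the $S(\theta)$.
- Over the same ring, $S\to\bigoplus_{y\in Y}E_Y/F_y^0$ is a split injection.

## 3. The Boyarsky principle

Let $p>d+1$ be a prime not dividing $M_0N$. Continuity of Frobenius in the indices is Dwork's Boyarsky principle [Dw]. We need an integral form of it.

**3.1. Frobenius.** Let $s\in\mathbb Z_p^r$, and let $py$ be off the walls. The connection $(L_y,\nabla_s)$ defines a logarithmic crystal whose cohomology is $H_y(s)$ [Ka]. If $\Phi$ is a local logarithmic lift of Frobenius, then $u_i=\Phi^*f_i/f_i^p\equiv1 \pmod p$. The formula
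$$x\mapsto\Phi^*(x)\prod_i u_i^{s_i},$$
which expresses $xf^s\mapsto\Phi^*(xf^s)$, gives a horizontal map $\Phi^*(L_y,\nabla_s)\to(L_{py},\nabla_{ps})$. The maps for different lifts are compatible with the Taylor isomorphisms. They define a morphism of crystals, and so a map
$$\varphi:H_y(s)\to H_{py}(ps),\qquad \varphi\circ f^m=f^{pm}\circ\varphi .$$

**3.2. Proposition.**

1. Let $L=\mathcal O(\sum n_jD_j)$ contain $L_{py}$, and let $c\geq1$. Modulo $p^c$, the composite of $\varphi$ with the map to the cohomology of $(L,\nabla_{ps})$ depends only on $L$, the chamber of $y$, and $s\bmod p^c$.
2. $\varphi(F_y^i)\subset p^iH_{py}(ps)$.
3. The $p$-adic cohomology of $U_N$ is crystalline at $p$, and its Frobenius on $H(\theta)$, $\theta\in\Theta$, is $\varphi:H(\theta)\to H(p\theta)$.

**Proof.** (1) The two crystals and the morphism between them depend mod $p^c$ only on these data.

(2) This is Mazur's estimate. Compute crystalline cohomology on divided power envelopes, with ideal $\mathcal I$, of local embeddings of $X$ into smooth logarithmic schemes with Frobenius lifts. By the filtered Poincaré lemma, $F^i$ is computed by the subcomplex with terms $\mathcal I^{[i-j]}\otimes\Omega^j\otimes L_y$. Frobenius is divisible by $p^{i-j}$ on the first factor, as $i\le d<p$, and by $p^j$ on the second.

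(3) The normalization of $X_{\mathbb Z_p}$ in $U_N$ is Kummer étale over $(X,D)$. A toric resolution of it is smooth and proper with relative normal crossing boundary, and has the same logarithmic cohomology. So the crystalline comparison theorem applies [Fa], [Be]. A lift $\Phi$ extends uniquely to the normalization, by $f^\theta\mapsto f^{p\theta}\prod u_i^{\theta_i}$. This is the formula in 3.1. ∎

**3.3. Iteration.** Put $c=2d\dim\mathfrak g+1$. On the $e$-th summand of $E$, Frobenius is $p^{-2ed}\varphi^{\otimes4e}$. By 3.2 it is integral on $F^0$, and its reduction there depends on $s$ only mod $p^c$. For $\theta\in\Theta\subset\mathbb Z_p^r$ put $\bar E(\theta)=E_\theta(\theta)\otimes\overline{\mathbb F}_p$. We obtain linear maps
$$\bar\varphi:F^0\bar E(\theta)\to\bar E(p\theta).$$
Multiplication by $p$ permutes the finite set $\Theta/\mathbb Z^r$, which we give the uniform probability measure. Using contiguity, define subspaces
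$$Q_0(\theta)=F^0\bar E(\theta),\qquad Q_{l+1}(p\theta)=\bar\varphi\big(Q_l(\theta)\big)\cap F^0\bar E(p\theta).$$
Call $\theta$ *$l$-stable* if $\dim Q_{l+1}(p\theta)=\dim Q_l(\theta)$. In that case $\bar\varphi\, Q_l(\theta)\subset F^0$.

**3.4. Lemma.**

1. If $\theta,\theta'\in p^{l+c}\Theta$ lie in one chamber, then $Q_l(\theta)=Q_l(\theta')$.
2. For every $\varepsilon>0$ there is an $l\le\operatorname{rk}E/\varepsilon$ such that the points that are not $l$-stable have measure at most $\varepsilon$.

**Proof.** (1) For $0\le j\le l$ the points $p^{-j}\theta$ and $p^{-j}\theta'$ lie in $\Theta$ and in one chamber, and they are divisible by $p^c$. Apply 3.2(1).

(2) The mean of $\dim Q_l$ lies in $[0,\operatorname{rk}E]$. From $l$ to $l+1$ it decreases by at least the measure of the unstable points. ∎

We say that $\chi$ is *exceptional at $p$* if the $p$-adic representation $S(\chi)$ of $\Gamma$ has a nonzero subrepresentation with finite image.

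**3.5. Proposition.** Let $Y$ be separating, let $\nu\geq l+c$, and put $q=p^{\nu+1}$. Suppose there are $m\in\mathbb Z^r$ and points $\xi_y\in\Theta$, $y\in Y$, such that

1. $\Delta_Y(-m)\not\equiv0\pmod p$;
2. $q\xi_y-m$ lies in the chamber of $y$;
3. $p^\nu\xi_y$ is $l$-stable.

Then $\chi$ is not exceptional at $p$.

**Proof.** Suppose that $0\neq\Sigma\subset S(\chi)$ has finite image. The sum of its conjugates is a crystalline representation of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ with finite image, and it is stable under the deck group acting on the first tensor factor. Its filtered Frobenius module is therefore a sum of nonzero subspaces
$$\Sigma(\theta)\subset \big(S(\theta)\cap F^0\big)\otimes\overline{\mathbb Q}_p\qquad(\theta\in\Theta/\mathbb Z^r),$$
on which Frobenius has finite order. Frobenius preserves the intersection of this sum with the lattice, so it is bijective there. The reductions $\bar\Sigma(\theta)\subset F^0\bar E(\theta)$ are nonzero and satisfy $\bar\varphi\,\bar\Sigma(\theta)=\bar\Sigma(p\theta)$. By induction, $\bar\Sigma(\theta)\subset Q_l(\theta)$.

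Put $\theta_y=p^\nu\xi_y$. If a wall $\langle v,\cdot\rangle=n$ separated two of these points, the wall $\langle v,\cdot\rangle=pn-\langle v,m\rangle$ would separate two points of $Y$. Its equation takes the value $-pn$ at $-m$, contrary to (1). So the $\theta_y$ lie in one chamber, and by 3.4 the space $Q=Q_l(\theta_y)$ does not depend on $y$.

By 3.2(1) the composite
$$Q\xrightarrow{\ \bar\varphi\ }\bar E(p\theta_y)\xrightarrow{\ f^m\ }\bar E(p\theta_y-m)\xrightarrow{\ \sim\ }E_Y(-m)\otimes\overline{\mathbb F}_p$$
does not depend on $y$ either. By (2) and (3) its image lies in $F_y^0$ for every $y\in Y$. But the image contains $\bar\Sigma(p\theta_y-m)$, a nonzero subspace of the fibre of $S$. This contradicts 2.5. ∎

## 4. Galois orbits of indices

**4.1. Lemma.** The discrepancy of $\Theta/\mathbb Z^r$ in $\mathbb R^r/\mathbb Z^r$ is $O(\delta^{-1/(2r+3)})$, where $\delta=\delta(\chi)$.

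**Proof.** For $0\neq v\in\mathbb Z^r$, the denominator $N_v$ of $\langle v,\theta\rangle$ is at least $\delta/|v|$. The $v$-th Fourier coefficient of our measure is a normalized Ramanujan sum, of absolute value at most $1/\phi(N_v)\le(2|v|/\delta)^{1/2}$. The Erdős–Turán–Koksma inequality bounds the discrepancy by $O(R^{-1}+R^{r+1/2}\delta^{-1/2})$ for any $R\geq1$. Take $R=\delta^{1/(2r+3)}$. ∎

**4.2. Proposition.** There is a $C$ such that $\chi$ is not exceptional at $p$ if $p>C$, $p\nmid N$ and $\delta(\chi)>p^C$.

**Proof.** Fix a separating set $Y$, and a number $\rho>0$ such that every chamber contains a cube of side $\rho$. Put $\varepsilon=\rho^r/(4|Y|)$ and $\nu=\lceil\operatorname{rk}E/\varepsilon\rceil+c$. Take $l$ from 3.4(2).

Fix $y\in Y$ and let $m$ run over $\{0,\dots,q-1\}^r$. The sets of $\xi$ satisfying 3.5(2) for the different $m$ are disjoint mod $\mathbb Z^r$. By 4.1 each has measure at least $\frac12(\rho/q)^r$, if $C$ is large. Hence the proportion of $m$ for which no such $\xi$ satisfies 3.5(3) is at most $2\varepsilon/\rho^r=1/(2|Y|)$. The proportion of $m$ violating 3.5(1) is at most $(\deg\Delta_Y)/p<1/2$. So some $m$ meets all the conditions. ∎

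If $N$ has many small prime factors and $\delta(\chi)$ is only moderately large, then $\Theta$ need not be dense at any scale $1/p$ with $p\nmid N$. It is still very dense along certain lines, and for uniform $G$ this suffices.

**4.3. Proposition.** Suppose that $G$ is uniform. There is a $C$ such that, whenever $\delta(\chi)>C$, there is a prime at which $\chi$ is not exceptional.

**Proof.** By 2.4(2) and compactness of the unit sphere, there are $0<\rho<1/2$ and finitely many triples $(Y,B,(\tau_y)_{y\in Y})$ with the following properties. In each triple $Y$ is separating, $B$ is a cube of side $2\rho$ on which $\Delta_Y$ has no zero, and $\tau_y\in\mathbb R$. For every unit vector $u$, one of the triples satisfies
$$B+\tau u\subset\text{chamber of }y\qquad\text{whenever }y\in Y,\ |\tau-\tau_y|<\rho .$$
The lattice $\mathbb Z^r+\mathbb Z\theta$ has covolume $1/N$, so it contains a vector $\lambda\neq0$ with $|\lambda|\le N^{-1/r}$. Take the triple for $u=\lambda/|\lambda|$. Note that $N\geq\delta(\chi)$ is large.

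We first choose $p$. By 4.1 the points $\eta\in\Theta\cap B$ have measure at least $\rho^r$. For each of them, the numerator of $\Delta_Y(\eta)$ is a nonzero integer with $O(\log N)$ prime factors. There are $\gg(\log N)^2/\log\log N$ primes in $(d+1,(\log N)^2]$ not dividing $M_0N$. One of them, $p$, divides at most half of these numerators.

Put $\varepsilon=\rho^r/(8|Y|)$ and choose $\nu$ and $l$ as in 4.2. Then $q=N^{o(1)}$. The points $\xi\in\Theta/\mathbb Z^r$ for which
$$q\xi-m\in B\quad\text{and}\quad\Delta_Y(-m)\not\equiv0\pmod p\quad\text{for some }m\in\mathbb Z^r\tag{$*$}$$
have measure at least $\rho^r/2$.

For $y\in Y$, let $\mathcal J_y$ be the interval of integers $j$ with $\big|jq|\lambda|-\tau_y\big|<\rho$. It has at least $N^{1/r-o(1)}$ elements. Write $\lambda\equiv b\theta$ and $\xi\equiv a\theta$ mod $\mathbb Z^r$, with $(a,N)=1$. Then $\xi\pm j\lambda\in\Theta$ exactly when $(a\pm jb,N)=1$. For either sign, inclusion–exclusion shows that the number of such $j\in\mathcal J_y$ is
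$$\kappa|\mathcal J_y|+O(N^{o(1)})=(1+o(1))\,\kappa|\mathcal J_y|,\qquad \kappa=\prod_{\pi\mid N,\ \pi\nmid b}(1-1/\pi),$$
where $\pi$ runs over primes. This is uniform in $\xi$.

Count in two ways the pairs $(\xi,j)$ with $j\in\mathcal J_y$, $\xi+j\lambda\in\Theta$ and $p^\nu(\xi+j\lambda)$ unstable. It follows that the points $\xi$ for which every admissible $j$ gives an unstable point have measure at most $2\varepsilon$. Since $2\varepsilon|Y|<\rho^r/2$, some $\xi$ satisfying $(*)$ avoids these sets for all $y$. Choosing a stable $j$ for each $y$ gives points $\xi_y=\xi+j\lambda$ as in 3.5. ∎

## 5. Galois monodromy

**5.1. Proposition.** If $\chi$ is not exceptional at $p$, the map $P_\chi^0\to\mathrm{Aut}(\mathfrak g(\chi))^0$ is onto.

**Proof.** Write $\mathfrak g$ for $\mathfrak g(\chi)$. The Lie algebra of the image is a $\Gamma$-stable subspace $\mathfrak h\subset\mathfrak g$. We first show that it is an ideal. Suppose that $e=\dim\mathfrak h>0$, and let $\psi$ be the character of $\Gamma$ on the line $\Lambda^e\mathfrak h$, spanned by $x$, say.

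The character $\psi$ is Hodge–Tate, so it comes from an algebraic Hecke character [Se], which has weight $0$. Let $\psi'$ be the transform of $\psi$ by complex conjugation in $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Then $\psi\psi'$ has trivial infinity type, hence finite order.

Complex conjugation maps $V_\chi$ to $V_{\chi^{-1}}$, and $\iota^*$ maps it back. Both respect the spaces $I_a$. Their composite takes $x$ to a vector $x'\in\Lambda^e\mathfrak g$ on which $\Gamma$ acts by $\psi'$. As $\chi$ is not exceptional, $x\otimes x'$ has zero projection to $S(\chi)$, so it is killed by $\mathfrak g$. This forces the line through $x$ to be $\mathfrak g$-stable. Thus $\mathfrak h$ is an ideal.

On the complementary ideal $\mathfrak h'$ the group $\Gamma$ acts through a finite quotient. For the same reason as before, $\mathfrak g$ kills $\mathfrak h'\otimes\mathfrak h'$. Since $\mathfrak h'$ is semisimple, $\mathfrak h'=0$. ∎

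**5.2.** We now drop the assumptions of 1.1. Given any $(U,f)$ over $k$, regard $\tilde U=U\sqcup U$ as a variety over $\mathbb Q$, mapped to $T$ by $f$ and $f^{-1}$. It satisfies 1.1. In every realization, the cohomology of $U$ is a direct summand of that of $\tilde U$. The groups $G$, $G'$ and $P_\chi^0$ are the images of the corresponding groups for $\tilde U$, and we define $G_\chi$ as an image in the same way.

If $G$ is uniform, so is $\tilde G$. Indeed, each simple factor of $\tilde{\mathfrak g}$ acts nontrivially on a summand that belongs to a conjugate of $(U,f^{\pm1})$. The image of the ideal $\operatorname{Lie}\tilde G^{[m]}$ on that summand contains the image of the factor, so the ideal contains the factor.

**5.3. Theorem on Galois monodromy.** There is a constant $C=C(U,f)$ with the following property. Let $\chi$ be a $p$-adic character of order $N$, where $p>C$, $p\nmid N$ and $\delta(\chi)>p^C$. Then $P_\chi$ normalizes the copy $G_\chi$ of $G$ and contains $G'_\chi$.

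**Proof.** By 5.2 we may assume 1.1. By 4.2 and 5.1, $P_\chi^0$ maps onto the adjoint group of $G'_\chi$. It remains to separate this quotient from the Galois action on the invariant tensors.

The sheaf $\mathcal L_\chi$ is trivial at $1\in T$. Hence $\bigoplus_{a\le a_0} I_a(\chi)$ is a $\Gamma$-equivariant quotient of
$$J=\bigoplus_{a\le a_0}H^*_{Z_a}(U^a_{\overline{\mathbb Q}},\overline{\mathbb Q}_p),$$
which does not depend on $\chi$. Take the Zariski closure of $\Gamma$ in $\mathrm{GL}(V_\chi)\times\mathrm{GL}(J)$, and let $R_\chi$ be the kernel of its second projection. Then $R_\chi\subset P_\chi\cap G_\chi$. By 5.1 the image of $\operatorname{Lie}R_\chi$ in $\mathfrak g(\chi)$ is an ideal. If it is all of $\mathfrak g(\chi)$, then taking commutators gives $G'_\chi\subset R_\chi$, as required.

Suppose the ideal is proper. Then it is proper for every conjugate of $\chi$. Put $w=(\dim J)^2+1$. Consider the disjoint union of $w$ copies of $U$, the $i$-th of them mapped by $f$ to the $i$-th factor of $T^w$. Its group is the product of $w$ copies of $G$, because the $i$-th factor of $(\mathbb Z^r)^w$ acts trivially on the other summands. Let $C_w$ be its constant in 4.2.

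Choose $a_1,\dots,a_w\in(\mathbb Z/N)^\times$ at random, and put $\boldsymbol\chi=(\chi^{a_1},\dots,\chi^{a_w})$. As in 4.1, a given nonzero relation of norm at most $p^{C_w}$ holds with probability at most $(2p^{C_w}/\delta(\chi))^{1/2}$. There are at most $(3p^{C_w})^{rw}$ such relations. So if $C$ is large, some choice has $\delta(\boldsymbol\chi)>p^{C_w}$.

By 4.2 and 5.1, the Lie algebra of the Zariski closure of $\Gamma$ in $\prod\mathrm{GL}(V_{\chi^{a_i}})\times\mathrm{GL}(J)$ maps onto $\mathfrak g(\boldsymbol\chi)=\bigoplus\mathfrak g(\chi^{a_i})$. The subalgebra that acts trivially on $J$ has codimension less than $w$. Yet its image is proper in each of the $w$ summands. This is a contradiction. ∎

**5.4. Corollary.** Let $r=1$. For all sufficiently large $N$ and every $\chi$ of order $N$, there is a prime for which $P_\chi\supset G'_\chi$. For arbitrary $r$ the same holds when $N$ is large and $\delta(\chi)>(\log N)^{2C}$.

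**Proof.** For large $N$ there is a prime in $(C,(\log N)^2]$ that does not divide $N$. ∎

The motivic Galois group of $V_\chi$ contains $P_\chi^0$, so it contains $G'_\chi$ too. In particular, if $r=1$ and infinitely many $V_\chi$ have complex multiplication, then $G^0$ is a torus. By the proof of 1.5(4), the module $H_K$ then splits into modules of rank one for some $\sigma_m$, $m\neq0$. That is, the contiguity relation of step $m$ is solved by gamma products.

**5.5. Theorem.** Suppose that $G$ is uniform. There is a $C=C(U,f)$ such that the following holds for every $\chi$ with $\delta(\chi)>C$.

1. For some prime, $P_\chi^0$ maps onto the adjoint group of $G'_\chi$. If $G'$ is irreducible on $H_K$, then $P_\chi\supset G'_\chi$ for that prime.
2. If $G'=\mathrm{SL}(H_K)$, then $P_\chi\supset\mathrm{SL}(V_\chi)$ for every prime $\ell$.

**Proof.** (1) Combine 5.2, 4.3 and 5.1. In the irreducible case $P^0_\chi\subset G'_\chi\cdot\mathbf G_m$, and we take commutators.

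(2) This is an instance of the independence of $\ell$ in type A, due to Serre and Hui [Hu]; we include the argument. Let $n=\dim V_\chi\geq 2$. The cohomology is concentrated in one degree, so by the trace formula the $V_\chi$ form a compatible system. The Zariski closure of the set of characteristic polynomials of Frobenius is thus independent of $\ell$. Comparing with the prime $p$ of (1), we see that the monodromy group of the semisimplified $\ell$-adic representation has rank $n-1$ modulo scalars. Its identity component, multiplied by the scalars, is therefore a Levi subgroup of $\mathrm{GL}_n$.

Suppose that this subgroup is proper. Over a finite extension there is then a subquotient of dimension $j$ with $0<j<n$. Its determinant is Hodge–Tate, so it comes from a Hecke character and has a $p$-adic counterpart $\psi$. For almost all Frobenius elements $\gamma$, the number $\psi(\gamma)$ is an eigenvalue of $\gamma$ on the $p$-adic space $\Lambda^jV_\chi$. The same relation holds on the monodromy group of $V_\chi\oplus\psi$, which contains $\mathrm{SL}_n\times1$. But a general element of $\mathrm{SL}_n$ has no eigenvalue $1$ on $\Lambda^j$. ∎

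## 6. Hypergeometric motives

**6.1. Proposition.** Let $f$ be a closed immersion of a geometrically irreducible $U$, with $n=\dim H_K\geq2$. Assume that:

1. the subvariety $f(x_1)f(x_2)=f(x_3)f(x_4)$ of $U^4$ has dimension $2d$, and has only two geometric components of that dimension;
2. for each $m\neq0$ and generic $s$, the function $f^m$ is not constant on the set of critical points of $f^s$.

Then $G'=\mathrm{SL}_n$ and $G$ is uniform.

**Proof.** As $U$ is affine, 1.3(1) shows that $H_K$ lies in degree $d$. By 1.5(2) for $\tilde U$, the invariants in $\operatorname{End}H_K\otimes\operatorname{End}H_K$ come from $H^{4d}$ with supports in the subvariety of (1). So they have dimension at most $2$; a similar count appears in [FFK]. Larsen's alternative [K1] says that a reductive subgroup of $\mathrm{GL}_n$ with this property contains $\mathrm{SL}_n$ or is finite modulo scalars. In the second case 1.5(4) would split $\operatorname{End}H_K$ into characters, giving at least $n^2$ invariants. Hence $G'=\mathrm{SL}_n$.

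For uniformity we let $s$ tend to infinity, following Matsubara-Heo and Telen [MT]. Let $O\subset K$ be the local ring of the hyperplane at infinity, and consider the complex $\mathrm{DR}_y$ over $O$ with differential $s_1^{-1}\nabla_s$. Its reduction is the Koszul complex of the form $\sum(s_i/s_1)\,\mathrm df_i/f_i$. This form has nonzero residues along $D$, and simple zeros on $U$ since the $\mathrm df_i$ generate $\Omega^1_U$. The cohomology of the complex is therefore a lattice in $H_K$. It is independent of $y$, hence stable under $\sigma_m$. On its reduction $\sigma_m$ acts linearly, and the eigenvalues are the values of $f^m$ at the critical points.

Suppose that $G^{[m]}\not\supset\mathrm{SL}_n$. By 1.5(4) it then acts on $\operatorname{End}H_K$ through a finite group. So the tensor powers of $\operatorname{End}H_K$ have only finitely many simple constituents for $\sigma_m$. The eigenvalues on the reduction of a stable lattice depend only on these constituents. It follows that the ratios of the values of $f^m$ at the critical points are roots of unity, and a multiple of $m$ violates (2). ∎

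For $z\in\overline{\mathbb Q}\setminus\{0,1\}$ let $U_z\subset(\mathbb A^1\setminus\{0,1\})^n$ be given by $x_1\cdots x_n=z$. For $\alpha,\beta\in\mathbb Q^n$ let $V_\ell(\alpha,\beta;z)$ be $H^{n-1}$ of $U_z$ with coefficients in the $\ell$-adic Kummer sheaf of
$$\prod_{i=1}^n x_i^{\alpha_i}(1-x_i)^{\beta_i-\alpha_i}.$$
This is the $\ell$-adic realization of the hypergeometric motive. Up to normalization, it is the fibre at $z$ of the convolution in [GM, 4.4].

**6.2. Theorem on hypergeometric motives.** For every $n\geq2$ and $z\in\overline{\mathbb Q}\setminus\{0,1\}$ there is a $C$ with the following property. Suppose that $\alpha,\beta\in\mathbb Q^n$ satisfy no relation
$$\sum_i(a_i\alpha_i+b_i\beta_i)\in\mathbb Z$$
in which $a_i,b_i$ are integers of absolute value at most $C$, not all zero, with $\sum(a_i+b_i)=0$. Then for every prime $\ell$, the Zariski closure of the Galois image in $\mathrm{GL}(V_\ell(\alpha,\beta;z))$ contains $\mathrm{SL}_n$.

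**Proof.** Take $f=(x_1,\dots,x_{n-1},1-x_1,\dots,1-x_n)$. Up to a twist of finite order, our representation is $V_\chi$ for the indices $\alpha_i-\alpha_n$ $(i<n)$ and $\beta_i-\alpha_i$. By inclusion–exclusion the Euler characteristic of $U_z$ is $(-1)^{n-1}n$, so the rank is $n$. By 5.5(2) it suffices to check the conditions of 6.1.

The products $x_ix_i'$ and $(1-x_i)(1-x_i')$ determine the unordered pair $\{x_i,x_i'\}$. So on the subvariety in (1), the second pair of points arises from the first pair $(x,x')$ by exchanging the coordinates in a subset $I\subset\{1,\dots,n\}$. This requires $\prod_Ix_i=\prod_Ix_i'$, a nontrivial condition unless $I$ is empty or everything. This proves (1).

The critical points are given by
$$x_i=\frac{\lambda-\alpha_i}{\lambda-\beta_i},\qquad 1-x_i=\frac{\alpha_i-\beta_i}{\lambda-\beta_i},\qquad\text{where}\quad\prod(\lambda-\alpha_i)=z\prod(\lambda-\beta_i).$$
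Let $f^m=\prod x_i^{m_i}(1-x_i)^{m_i'}$, with $m_n=0$. Up to a factor independent of $\lambda$, its value at a critical point is
$$\prod_i(\lambda-\alpha_i)^{m_i}\prod_j(\lambda-\beta_j)^{-m_j-m_j'}.$$
Let $\alpha_i$ tend to $\beta_j$, the other parameters being generic. For exactly one root $\lambda$, both $\lambda-\alpha_i$ and $\lambda-\beta_j$ vanish to first order. For the other roots no factor vanishes. If the displayed product is the same for all roots, it follows that $m_i=m_j+m_j'$ for all $i,j$. Hence $m=0$, which proves (2). ∎

**6.3. Theorem.** Let $b_0,\dots,b_n$ be distinct algebraic numbers, $n\geq2$. There is a $C$ such that the following holds whenever $(a_0/N,\dots,a_n/N)$ satisfies no nonzero integral relation mod $\mathbb Z$ with coefficients of absolute value at most $C$. For every $\ell$, the $\ell$-adic monodromy group of each primitive eigenspace in $H^1$ of the curve
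$$w^N=\prod_i(x-b_i)^{a_i}$$
contains $\mathrm{SL}_n$.

**Proof.** Take $U=\mathbb A^1\setminus\{b_i\}$ and $f_i=x-b_i$. The products $(x-b_i)(x'-b_i)$ determine $\{x,x'\}$, which gives 6.1(1). As $s_i\to0$, one zero of $\sum s_j/(x-b_j)$ tends to $b_i$ and the others stay in $U$. So $f^m$ can be constant on these zeros only if every $m_i$ is zero. This gives 6.1(2). Apply 5.5(2). ∎

**6.4. Remark.** Some hyperplanes must be excluded in 6.2: the motive is reducible when $\alpha_i-\beta_j\in\mathbb Z$, and Kummer's evaluation at $z=-1$ gives another example. We have not made the constants explicit. When $r>1$ and $G$ is not uniform, we do not know whether the power of $\log N$ in 5.4 can be replaced by a constant.
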